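\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\secref}[1]{\S\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Pin}{\mathrm{Pin}}
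\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}

\begin{document}
\title[Rohlin's theorem with local coefficients]{Rohlin's theorem with local coefficients and nonsmoothable $4$-manifolds of smooth homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the $\Pin^-(2)$-monopole equations to prove a version of Rohlin's theorem for the pieces of a smooth $4$-manifold whose second Betti number with local coefficients is zero.
As an application, we construct a closed oriented topological $4$-manifold which has trivial Kirby-Siebenmann invariant and is homotopy equivalent to a smooth manifold, but which has no smooth structure.
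Its second Betti number is zero.
We also give a nonorientable example, and show that the smooth surgery sequence of a closed smooth $4$-manifold need not be exact at the normal invariants.
\end{abstract}
\keywords{4-manifold, nonsmoothable manifold, Rohlin's theorem, Seiberg-Witten equations}
\subjclass[2020]{57K41, 57K40, 57R67}
\maketitle

\section{Introduction}\label{sec:intro}

N.~Nakamura \cite{N} introduced the $\Pin^-(2)$-monopole equations in order to carry the theorems of Donaldson \cite{D1,D2} and Furuta \cite{Furuta} over to intersection forms with local coefficients, following the work of Fr{\o}yshov \cite{Froyshov} with instantons.
He obtained in this way nonsmoothable $4$-manifolds which satisfy Rohlin's theorem and the $10/8$-inequality.
These examples share two features with those of \cite{D1,Furuta,FHMT}.
First, the obstruction is read off from the cohomology ring of the manifold or of a finite covering, so that it excludes a whole homotopy type.
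Second, the signature is nonzero.
As far as we know, the same is true of every closed $4$-manifold with trivial Kirby-Siebenmann invariant which has been proved to be nonsmoothable.

This paper shows that neither feature is necessary.
We construct a nonsmoothable closed $4$-manifold with trivial Kirby-Siebenmann invariant which has $b_2=0$ and the homotopy type of a smooth manifold (\thmref{thm:nonsmooth}).

Let us fix some notation.
For an oriented $4$-manifold $X$ and a bundle $l\to X$ of infinite cyclic groups, put $\lambda=l\otimes\R$, and let $b_q(X;l)$ be the rank of $H^q(X;l)$.
We call a spin structure on $TX\oplus\lambda\oplus\lambda$ an {\it $l$-spin structure} on $X$.
It exists if and only if
\begin{equation}\label{eq:w2}
w_2(X)=w_1(\lambda)^2,
\end{equation}
which is the hypothesis of the $10/8$-type inequality in \cite{N}.
Over a region where $l$ is trivialized, an $l$-spin structure is the same as a spin structure.
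We write $\ks(X)\in\Z/2$ for the Kirby-Siebenmann invariant.

The first part of the paper proves the following constraint.

\begin{Theorem}\label{thm:Rohlin}
Let $X$ be a closed connected oriented smooth $4$-manifold with a nontrivial $\Z$-bundle $l$ and an $l$-spin structure, and suppose that $b_2(X;l)=0$.
Let $X=X_0\cup_YX_1$ be a splitting along a closed smooth hypersurface $Y$.
Suppose that $l$ is trivialized over $Y$, so that $Y=\partial X_0$ inherits a spin structure.
Then every compact smooth spin $4$-manifold $Z$ with spin boundary $Y$ satisfies
$$
\sign(Z\cup_YX_1)\equiv 0 \mod 16.
$$
\end{Theorem}

Thus Rohlin's congruence holds for $Z\cup_YX_1$, although this manifold need not be spin.
None of $Y$, $X_0$, $X_1$ is required to be connected.

Here is an outline of the proof.
The hypersurface $Y$ determines a path of flat connections.
At each end of the path, the $\Pin^-(2)$-monopole map has a $\Z/4$-symmetry, and the generator of $\Z/4$ is a complex structure on the spinors.
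Since $b_2(X;l)=0$, the monopole map has a degree, which is constant along the path once an orientation has been chosen.
The symmetry forces the degree at either end to be $1$ modulo $4$ for the complex orientation at that end.
Hence the two complex orientations agree.
On the other hand, an excision argument shows that they differ by $(-1)^{\sign(Z\cup X_1)/8}$.

In the second part, we use topological surgery to construct a manifold on which this constraint can be tested.

\begin{Theorem}\label{thm:star}
There exist a closed connected oriented smooth $4$-manifold $M$, a nontrivial $\Z$-bundle $l\to M$, and a closed topological $4$-manifold $M^*$ with the following properties\textup{:}
\begin{enumerate}
\item $M$ has the rational homology of $S^1\times S^3$.
\item $w_2(M)=w_1(\lambda)^2$, and $b_q(M;l)=0$ for all $q$.
\item $M^*$ is homotopy equivalent to $M$, and $\ks(M^*)=1$.
\end{enumerate}
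\end{Theorem}

\begin{Remark}
(1) The assumption $b_2(X;l)=0$ in \thmref{thm:Rohlin} cannot be dropped.
An Enriques surface satisfies \eqref{eq:w2} and has signature $-8$, and we may take $X_0$ and $Z$ to be balls.\\
(2) The degree of the monopole map in this setting was first used by Miyazawa \cite{Miyazawa}, who detected exotic projective planes in $S^4$ by its absolute value.
Baraglia \cite{Baraglia} studied it over the torus of flat connections.
He proved that, when the index and $b_+(X;l)$ vanish, the degree is odd and the index bundle is orientable.
\thmref{thm:Rohlin} comes from a $\Z/4$-equivariant refinement of these two statements.\\
(3) The manifold $M$ is a quotient of $S^2\times S^2$ by the quaternion group, with its two singular points removed and the resulting ends glued together.
The passage from $M$ to $M^*$ is a case of the star construction \cite{FQ,Teichner}.
Normal invariants of the same kind were used for quaternionic space forms by Cappell and Shaneson \cite{CS}.
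\end{Remark}

The main application of these two theorems is the following.

\begin{Theorem}\label{thm:nonsmooth}
There exists a closed oriented topological $4$-manifold $X$ such that
\begin{enumerate}
\item $\ks(X)=0$,
\item $X$ is homotopy equivalent to a smooth $4$-manifold,
\item $X$ has the rational homology of $(S^1\times S^3)\#(S^1\times S^3)$, and
\item $X$ admits no smooth structure.
\end{enumerate}
In fact, we can take $X=M^*\#M^*$.
\end{Theorem}

So the homotopy type and the Kirby-Siebenmann invariant of a closed $4$-manifold do not determine whether it is smoothable.
Every intersection form of $X$, for any covering and any local coefficients, is realized by a smooth manifold.

A nonorientable $4$-manifold has only coverings of signature zero, and we know of no earlier proof that such a manifold with $\ks=0$ is nonsmoothable.
(See \cite[Question G]{Torres} for an undecided case.)
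Let ${*\RP^4}$ be the homotopy projective space with $\ks=1$ constructed by Ruberman \cite{Ruberman}.
Ruberman and Stern \cite{RS} showed that its connected sum with the nonsmoothable homotopy $\CP^2$ is smoothable.
The sum with $M^*$ behaves differently.

\begin{Theorem}\label{thm:nonori}
The closed nonorientable $4$-manifold $M^*\#{*\RP^4}$ has $\ks=0$ and is homotopy equivalent to a smooth manifold, but admits no smooth structure.
\end{Theorem}

The theorems of Donaldson and Furuta show that smooth surgery fails for certain $4$-dimensional Poincar\'e complexes; see \cite{KT}.
Our last application shows that it also fails when the target is itself a smooth manifold.

\begin{Theorem}\label{thm:surgery}
There is a smooth degree one normal map to the closed smooth $4$-manifold $M\#M$ which has trivial surgery obstruction, but which is not normally bordant, even topologically, to a homotopy equivalence from a smooth manifold.
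\end{Theorem}

\begin{Remark}
The manifolds in Theorems \ref{thm:nonsmooth} and \ref{thm:nonori} become smoothable after connected sum with enough copies of $S^2\times S^2$ \cite[\S8.6]{FQ}.
Their Euler characteristics are $-2$ and $-1$, and our method needs a negative Euler characteristic.
For example, let $\Sigma_1$ be the rational homology sphere with $\pi_1=\Z/2$ and $\ks=1$ which appears in \cite[\S2]{N} and \cite{Teichner}.
It has $b_2(\Sigma_1;l)=2$ for the nontrivial $l$, and we do not decide whether $\Sigma_1\#\Sigma_1$ is smoothable.
\end{Remark}

The paper is organized as follows.
Section 2 derives the three applications from \thmref{thm:Rohlin} and \thmref{thm:star}.
Section 3 describes the path of Dirac operators and compares the complex orientations at its ends.
Section 4 defines the degree of the $\Pin^-(2)$-monopole map along this path.
\thmref{thm:Rohlin} is proved in Section 5, and \thmref{thm:star} in Section 6.

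\section{Applications}\label{sec:applications}

Throughout this section we assume \thmref{thm:Rohlin} and \thmref{thm:star}.
We use the following facts about closed topological $4$-manifolds \cite[\S10.2]{FQ}.
The invariant $\ks$ is additive under connected sum and vanishes on smooth manifolds.
For a spin manifold, it equals $\sign/8$ modulo $2$.

For a connected sum, the classical obstruction to smoothing is the sum of the invariants of the summands.
The next theorem gives a condition under which each of them is an obstruction by itself.

\begin{Theorem}\label{thm:sum}
For $i=0,1$, let $V_i$ be a closed connected oriented topological $4$-manifold with a nontrivial $\Z$-bundle $l_i$ such that $w_2(V_i)=w_1(\lambda_i)^2$ and $b_2(V_i;l_i)=0$.
If $V_0\#V_1$ is smoothable, then $\ks(V_0)=\ks(V_1)=0$.
\end{Theorem}

\begin{proof}
Fix a smooth structure on $X=V_0\#V_1$, and put $l=l_0\#l_1$.
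Then $b_2(X;l)=0$ and \eqref{eq:w2} holds.
Choose an $l$-spin structure on $X$.
Note that $\sign(V_1)=0$.
Indeed, the signature of the double covering is $2\sign(V_1)$, and it is also the sum of $\sign(V_1)$ and the signature of the form on $H^2(V_1;l_1)$.

The neck of the connected sum is an open set $U\subset X$ homeomorphic to $S^3\times\R$.
Trivialize $l$ over $U$, so that $U$ has a spin structure.
Approximate the projection $U\to\R$ by a proper function which is smooth for the smooth structure of $X$, and let $Y$ be a regular level set.
Then $X=X_0\cup_YX_1$ with $X_1=C\cup V_1^\circ$.
Here $V_1^\circ$ is $V_1$ minus an open ball, and $C\subset U$ is a compact topological cobordism from $Y$ to a sphere $S^3\times\{t\}$.

Choose a compact smooth spin $4$-manifold $Z$ with spin boundary $Y$.
The closed topological manifold $Z'=Z\cup_YC\cup B^4$ is spin, and the smooth manifold $\hat X=Z\cup_YX_1$ is homeomorphic to $Z'\#V_1$.
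Therefore, modulo $2$,
$$
0=\ks(\hat X)\equiv\ks(V_1)+\tfrac18\sign(Z')=\ks(V_1)+\tfrac18\sign(\hat X).
$$
The last term is even by \thmref{thm:Rohlin}, and so $\ks(V_1)=0$.
The same argument applies to $V_0$.
\end{proof}

Orient $M^*$ so that the homotopy equivalence $M^*\to M$ has degree one, and pull $l$ back to $M^*$.
Since Stiefel-Whitney classes are homotopy invariant, $M^*$ satisfies the assumptions on $V_i$ in \thmref{thm:sum}, with either orientation.

\begin{proof}[Proof of \thmref{thm:nonsmooth}]
The manifold $X=M^*\#M^*$ has $\ks(X)=1+1=0$.
It is homotopy equivalent to $M\#M$, which gives (2) and (3).
It is nonsmoothable by \thmref{thm:sum}.
\end{proof}

\begin{proof}[Proof of \thmref{thm:nonori}]
The manifold $M^*\#{*\RP^4}$ has $\ks=0$ and is homotopy equivalent to $M\#\RP^4$.
The universal covering of ${*\RP^4}$ is homeomorphic to $S^4$ by Freedman's theorem.
Hence the orientation covering of $M^*\#{*\RP^4}$ is $M^*\#(-M^*)$, which is nonsmoothable by \thmref{thm:sum}.
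A smooth structure on the base would lift to this covering.
\end{proof}

For the last application, and again in \secref{sec:star}, we need the description of normal maps in dimension $4$; see \cite{KT}.
Let $V$ be a compact connected oriented topological $4$-manifold.
Degree one normal maps $f\colon V'\to V$ which are homeomorphisms on the boundary are classified, up to normal bordism, by
\begin{equation}\label{eq:normal}
[V/\partial V,G/\TOP]\cong H^2(V,\partial V;\Z/2)\oplus\Z.
\end{equation}
The first coordinate is the Kervaire class $k(f)$, which is pulled back from $H^2(G/\TOP;\Z/2)$.
The second is $(\sign(V')-\sign(V))/8$.
Moreover,
\begin{equation}\label{eq:ks}
\ks(V')-\ks(V)\equiv\langle k(f)^2,[V]\rangle+\tfrac18(\sign(V')-\sign(V))\mod 2.
\end{equation}
In particular, the Kervaire class $k$ of the homotopy equivalence $M^*\to M$ satisfies $\langle k^2,[M]\rangle=1$.

\begin{proof}[Proof of \thmref{thm:surgery}]
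Let $\eta\in[M\#M,G/\TOP]$ be the normal invariant of the connected sum of two copies of $M^*\to M$.
Its surgery obstruction is trivial.
The only obstruction to lifting $\eta$ to $G/\mathrm{O}$ is $\ks(M^*\#M^*)=0$.
Thus $\eta$ is represented by a smooth normal map.

Suppose that $\eta$ is represented by a homotopy equivalence $g\colon X\to M\#M$ with $X$ smooth.
Let $\xi$ be the stable vector bundle over $M\#M$ with $g^*\xi\cong TX$.
Give $M\#M$ the bundle $l\#l$, which we again call $l$.
Since $w_2(\xi)=w_1(\lambda)^2$, we can choose a spin structure on $\xi\oplus\lambda\oplus\lambda$.
It pulls back to a $g^*l$-spin structure on $X$, and $b_2(X;g^*l)=0$.

Make $g$ transverse to the connected sum sphere $S$, and put $Y=g^{-1}(S)$.
Then $X=X_0\cup_YX_1$, where $X_1$ is the preimage of one of the punctured summands $M^\circ$.
Trivializations of $l$ and $\xi$ over $S$ give a stable framing of $Y$.
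This framing is compatible with the inherited spin structure on $Y$, because $\xi|_S$ has only one spin structure.
The map $Y\to S$ has degree one, and the $J$-homomorphism $\pi_3(\SO)\to\Omega_3^{\mathrm{fr}}$ is onto.
So we can choose the trivialization of $\xi|_S$ in such a way that $Y$ bounds a stably framed smooth $4$-manifold $Z$.

Use this trivialization to extend $\xi|_{M^\circ}$ over $M$, and extend $g|_{X_1}$ by mapping $Z$ to the missing ball.
We obtain a degree one normal map $\hat g$ from $\hat X=Z\cup_YX_1$ to $M$.
Over $M^\circ$ its normal invariant is the restriction of $\eta$.
Since $H^2(M;\Z/2)\to H^2(M^\circ;\Z/2)$ is injective, $k(\hat g)=k$.
Both $\hat X$ and $M$ are smooth, and hence \eqref{eq:ks} gives $\sign(\hat X)\equiv 8$ modulo $16$.
This contradicts \thmref{thm:Rohlin}.
\end{proof}

\section{$l$-spin structures and Dirac operators}\label{sec:Dirac}

In this section, $X$ is a closed oriented Riemannian $4$-manifold with a $\Z$-bundle $l$ and an $l$-spin structure.
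We make no assumption on its Betti numbers, and $X$ may be disconnected.

\subsection{Spinor bundles}\label{subsec:spinor}

Embed $\SO(4)\times\{\pm1\}$ in $\SO(6)$ by $(g,e)\mapsto g\oplus e\oplus e$.
Its preimage in $\Spin(6)$ is isomorphic to
$$
\Spin(4)\times_{\{\pm1\}}\langle j\rangle,\qquad
\langle j\rangle=\{\pm1,\pm j\}\subset\Pin^-(2)=\U(1)\cup j\U(1).
$$
So an $l$-spin structure is a principal bundle for this group.
In the language of \cite[\S3]{N}, it gives a $\Spin^{c_-}$-structure with $E=\underline{\R}\oplus\lambda$, together with a flat connection $A_0$ on $E$.

The spinor bundles $S^\pm$ are associated with the representations on $\HH$ in which $[q_+,q_-,u]$ acts by $\phi\mapsto q_\pm\phi u^{-1}$.
Clifford multiplication $\rho$ acts from the left, and therefore commutes with right multiplication $R_v\phi=\phi v$ by quaternions.
The operator $R_j$ is globally defined on $S^\pm$.
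The operator $R_i$ is globally defined as a map $\lambda\otimes S^\pm\to S^\pm$.
Where $l$ is trivialized, $S^\pm$ are the usual spinor bundles, and $R_v$ is defined for every $\HH$-valued function $v$.

Let $D\colon\Gamma(S^+)\to\Gamma(S^-)$ be the Dirac operator of $A_0$.
It is complex linear for the complex structure $R_j$.
Its real index is $-\sign(X)/4$ by \cite[\S4(vi)]{N}, and so
\begin{equation}\label{eq:index}
\ind_\C D=-\tfrac18\sign(X).
\end{equation}
The Dirac operators of the other connections on $E$ are
$$
D_a\phi=D\phi+\rho(a)\phi\, i,\qquad a\in\Omega^1(X;\lambda).
$$
We regard these as real Fredholm operators from $L^2_k$ to $L^2_{k-1}$, for a fixed $k>4$.

\subsection{A path of Dirac operators}\label{subsec:path}

Suppose that
$$
X=X_0\cup(Y\times[0,1])\cup X_1,
$$
that the metric is a product on the collar $Y\times[0,1]$, and that $l$ is trivialized there.
Choose a smooth function $h\colon X\to[0,1]$ which depends only on the collar coordinate, and which equals $0$ near $X_0$ and $1$ near $X_1$.
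The form
$$
\alpha=\tfrac\pi2\,dh
$$
is supported in the collar, so we may regard it as a closed $\lambda$-valued $1$-form on $X$.
We shall study the path $D_{t\alpha}$, $0\le t\le1$.
On the collar,
\begin{equation}\label{eq:conj}
D_{t\alpha}=R_{g_t}^{-1}DR_{g_t},\qquad g_t=\exp(i\pi th/2).
\end{equation}

Define two complex structures on $S^\pm$ by
$$
J_0=R_j,\qquad J_1=R_{\exp(i\pi h)j}.
$$
The second is globally defined, since it equals $R_j$ on $X_0$ and $-R_j$ on $X_1$.
On the collar we have $J_1=R_{g_1}^{-1}R_jR_{g_1}$.
Hence $J_1$ commutes with $D_\alpha$, by \eqref{eq:conj}.
Both $J_0$ and $J_1$ anticommute with $R_i$, and we obtain
\begin{equation}\label{eq:sym}
J_sD_{s\alpha+a}=D_{s\alpha-a}J_s\qquad(s=0,1).
\end{equation}

\subsection{The sign of the path}\label{subsec:sign}

The determinant line of a complex linear Fredholm operator has a canonical orientation, which we call the complex orientation.

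\begin{Definition}
Let $F_t$, $0\le t\le1$, be a path of real Fredholm operators.
Suppose that $F_0$ and $F_1$ are complex linear for complex structures $J_0$ and $J_1$, respectively.
The {\it sign} of $(F_t,J_0,J_1)$ is $+1$ if the complex orientations of $\det F_0$ and $\det F_1$ extend to an orientation of the determinant line bundle over $[0,1]$, and is $-1$ otherwise.
\end{Definition}

The following properties are immediate from the definition.
\begin{enumerate}
\item[(a)] The sign is multiplicative under direct sums.
\item[(b)] It is unchanged if we add to $F_t$ a compact operator which commutes with $J_0$ and $J_1$.
It is also unchanged if we conjugate all the data by a continuous path of isomorphisms.
\item[(c)] If $F_t$ is constant, the sign is $+1$ when $J_1=J_0$, and is $(-1)^{\ind_\C F_0}$ when $J_1=-J_0$.
\end{enumerate}
We write $\varepsilon(X_0,X_1)$ for the sign of $(D_{t\alpha},J_0,J_1)$.

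\begin{Proposition}\label{prop:sign}
Let $Z$ be a compact smooth spin $4$-manifold with spin boundary $Y=\partial X_0$.
Then
$$
\varepsilon(X_0,X_1)=(-1)^{\sign(Z\cup_YX_1)/8}.
$$
\end{Proposition}

\begin{proof}
We use the cut-and-paste argument familiar from relative index theory ({\it cf.} \cite{GL}).
Put $Z_0=Z$ and $Z_1=-Z$, with the trivial $\Z$-bundle and with metrics extending that of the collar.
For $A\in\{X_0,Z_0\}$ and $B\in\{X_1,Z_1\}$, the closed manifold
$$
[A,B]=A\cup(Y\times[0,1])\cup B
$$
has all the structure of \secref{subsec:path}, and hence a sign $\varepsilon(A,B)$.
The spinor bundles of these four manifolds are identified over the collar.

Put $\theta=\pi h/2$.
For spinors $\phi$ on $[X_0,X_1]$ and $\psi$ on $[Z_0,Z_1]$, define
$$
T(\phi,\psi)=(\phi\cos\theta+\psi\sin\theta,\ -\phi\sin\theta+\psi\cos\theta).
$$
This equals $(\phi,\psi)$ where $h=0$ and $(\psi,-\phi)$ where $h=1$.
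So its first component is a spinor on $[X_0,Z_1]$, its second is a spinor on $[Z_0,X_1]$, and $T$ is an isomorphism on each Sobolev space.
Since its coefficients are real, $T$ commutes with $J_0$ and $J_1$.
Furthermore,
$$
T^{-1}(D_{t\alpha}\oplus D_{t\alpha})T-(D_{t\alpha}\oplus D_{t\alpha})
=\begin{pmatrix}0&\rho(d\theta)\\-\rho(d\theta)&0\end{pmatrix}.
$$
The right-hand side has order zero, and hence is compact from $L^2_k$ to $L^2_{k-1}$.
It commutes with $J_0$ and $J_1$.
By (a) and (b),
\begin{equation}\label{eq:excision}
\varepsilon(X_0,X_1)\,\varepsilon(Z_0,Z_1)=\varepsilon(X_0,Z_1)\,\varepsilon(Z_0,X_1).
\end{equation}

On $[A,Z_1]$, the function $g_t$ of \eqref{eq:conj} equals $1$ on $A$, and $l$ is trivialized on the rest of the manifold.
So $R_{g_t}$ is globally defined.
It conjugates $(D_{t\alpha},J_0,J_1)$ to $(D,R_j,R_j)$.
Therefore $\varepsilon(X_0,Z_1)=\varepsilon(Z_0,Z_1)=1$.

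On $[Z_0,X_1]$, we use instead $g'_t=\exp(i\pi t(h-1)/2)$, which equals $1$ on $X_1$.
Again $R_{g'_t}$ is globally defined and conjugates $D_{t\alpha}$ to $D$.
This time, it carries $J_1$ to right multiplication by
$$
(g'_1)^{-1}\exp(i\pi h)\,j\,g'_1=(g'_1)^{-2}\exp(i\pi h)\,j=-j.
$$
By (c) and \eqref{eq:index}, $\varepsilon(Z_0,X_1)=(-1)^{\sign(Z\cup X_1)/8}$.
Now the proposition follows from \eqref{eq:excision}.
\end{proof}

\section{$\Pin^-(2)$-monopole equations}\label{sec:monopole}

We keep the notation of \secref{subsec:path}.
From now on, $X$ is connected, $l$ is nontrivial, and $b_2(X;l)=0$.
Then $\sign(X)=0$, as in the proof of \thmref{thm:sum}, and $D$ has index zero.

\subsection{The monopole map along the path}

Let $q\colon\Gamma(S^+)\to\Omega^+(X;\lambda)$ be the quadratic map of \cite[\S4(ii)]{N}, which is given by a real constant multiple of $\phi i\bar\phi$.
We choose the constant so that the $\Pin^-(2)$-monopole equations read
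$$
D_a\phi=0,\qquad d^+a=q(\phi).
$$
If a unit quaternion $v$ anticommutes with $i$, then $vi\bar v=-i$.
Hence
\begin{equation}\label{eq:q}
q(J_s\phi)=-q(\phi)\qquad(s=0,1).
\end{equation}

Define Hilbert spaces
\begin{align*}
\VV&=L^2_k\bigl(\Gamma(S^+)\oplus d^*\Omega^2(X;\lambda)\bigr),\\
\WW&=L^2_{k-1}\bigl(\Gamma(S^-)\oplus\Omega^+(X;\lambda)\bigr).
\end{align*}
Since $b_2(X;l)=0$, Hodge theory shows that $d^+$ is an isomorphism between their second summands.
For $0\le t\le1$, define $\mu_t\colon\VV\to\WW$ by
$$
\mu_t(\phi,a)=(D_{t\alpha+a}\phi,\ d^+a-q(\phi)).
$$
As $\alpha$ is closed, this is the monopole map of \cite[\S6(i)]{N} over the flat connection determined by $t\alpha$, restricted to coexact forms.
We have $\mu_t=L_t+c$, where
$$
L_t=D_{t\alpha}\oplus d^+,\qquad c(\phi,a)=(\rho(a)\phi\,i,\,-q(\phi)).
$$
The operator $L_t$ is Fredholm of index zero, and $\det L_t=\det D_{t\alpha}$.
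The smooth map $c$ sends bounded sets to relatively compact sets, by the Sobolev multiplication theorem and Rellich's theorem.

The only further analytic fact we need is the a priori estimate which follows from the Weitzenb\"ock formula.

\begin{Proposition}[{\cite[Proposition 6.1]{N}}; {\it cf.} \cite{BF}]\label{prop:bound}
The union of the sets $\mu_t^{-1}(0)$, $0\le t\le1$, is bounded in $\VV$.
\end{Proposition}

For $s=0,1$, let a generator of $\Z/4$ act on $\VV$ and $\WW$ by $J_s$ on spinors and by $-1$ on forms.
By \eqref{eq:sym} and \eqref{eq:q}, the maps $\mu_s$ and $L_s$ are equivariant for this action.

\subsection{The degree}

Let $K\colon\VV\to\WW$ be an operator of finite rank such that $L_t+K$ is invertible.
The determinant line of an invertible operator is canonically oriented.
Transporting this orientation along the segment from $L_t+K$ to $L_t$, we get an orientation $o(K)$ of $\det L_t$.
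Both orientations arise in this way.
Two choices satisfy $o(K)=o(K')$ if and only if $(L_t+K')^{-1}(L_t+K)$, which differs from the identity by an operator of finite rank, has positive determinant.

The map
\begin{equation}\label{eq:LS}
(L_t+K)^{-1}\mu_t=\id+(L_t+K)^{-1}(c-K)
\end{equation}
is a compact perturbation of the identity of $\VV$.
By \propref{prop:bound}, it has a Leray-Schauder degree at $0$ on every sufficiently large ball.
By the product formula, this degree depends on $K$ only through $o=o(K)$.
We denote it by $\deg(\mu_t,o)$.

\begin{Lemma}\label{lem:compare}
Let $o_s$ be the complex orientation of $\det L_s=\det D_{s\alpha}$ for $s=0,1$.
Then
$$
\deg(\mu_1,o_1)=\varepsilon(X_0,X_1)\deg(\mu_0,o_0).
$$
\end{Lemma}

\begin{proof}
The product formula gives $\deg(\mu_t,-o)=-\deg(\mu_t,o)$.
An operator $K$ which makes $L_t+K$ invertible also does so for nearby values of $t$, and the orientations $o(K)$ then vary continuously.
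By \propref{prop:bound} and homotopy invariance, $\deg(\mu_t,o)$ is constant when $o$ is transported along the path.
By the definition of the sign, $o_0$ is transported to $\varepsilon(X_0,X_1)o_1$.
\end{proof}

\section{Proof of \thmref{thm:Rohlin}}\label{sec:proof}

It remains to compute the two degrees in \lemref{lem:compare} modulo $4$.
The following is a case of the classical congruences for equivariant maps ({\it cf.} \cite{Dieck}).
We include the short proof.

\begin{Lemma}\label{lem:mod4}
Let $\Z/4$ act orthogonally on a real Hilbert space $H$, freely outside a closed invariant subspace $F$.
Let $C\colon H\to H$ be a smooth equivariant map which sends bounded sets to relatively compact sets and vanishes on $F$.
Suppose that $\id+C$ has no zeros on the boundary of a ball $B$ centered at $0$.
Then its degree on $B$ is congruent to $1$ modulo $4$.
\end{Lemma}

\begin{proof}
We may compose $C$ with the orthogonal projection to a sufficiently large finite dimensional invariant subspace, and restrict to this subspace.
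This changes neither the degree nor the assumptions.
So suppose that $H$ is finite dimensional.

Let $r$ be the radius of $B$.
On a neighborhood $N$ of $F\cap B$ in $B$, we have $|C|<r$.
Choose an invariant smooth function $\beta\colon B\to[0,1]$ which vanishes near $F\cap B$ and equals $1$ outside $N$.
The linear homotopy from $\id+C$ to $\id+\beta C$ has no zeros on $\partial B$.

The map $\id+\beta C$ is the identity near $F\cap B$.
Its zeros therefore consist of the origin, with local degree $1$, and a compact subset of the interior of $B$ on which the action is free.
After a small equivariant perturbation supported near this subset, all zeros are nondegenerate.
Those other than the origin form orbits of four points.
The differentials at the points of an orbit are conjugate to one another, so their determinants have the same sign.
\end{proof}

\begin{Proposition}\label{prop:mod4}
For $s=0,1$, we have $\deg(\mu_s,o_s)\equiv1$ modulo $4$.
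\end{Proposition}

\begin{proof}
The operator $D_{s\alpha}$ is $J_s$-linear and has index zero.
So there is a $J_s$-linear operator $K$ of finite rank on spinors such that $D_{s\alpha}+K$ is invertible.
Extend $K$ by zero on forms.
The segment from $D_{s\alpha}+K$ to $D_{s\alpha}$ consists of complex linear operators, and hence $o(K)=o_s$.

With this choice of $K$, the map \eqref{eq:LS} is $\Z/4$-equivariant.
After averaging the inner product of $\VV$, we may assume that the action is orthogonal.
Since $J_s^2=-1$, the action is free outside the subspace $F=\{\phi=0\}$.
Both $c$ and $K$ vanish on $F$.
Now apply \lemref{lem:mod4}.
\end{proof}

\begin{proof}[Proof of \thmref{thm:Rohlin}]
Insert a collar along $Y$, and choose a metric which is a product on it.
By \lemref{lem:compare} and \propref{prop:mod4}, we have $\varepsilon(X_0,X_1)\equiv1$ modulo $4$.
Hence $\varepsilon(X_0,X_1)=1$.
By \propref{prop:sign}, the integer $\sign(Z\cup_YX_1)/8$ is even.
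\end{proof}

\section{Proof of \thmref{thm:star}}\label{sec:star}

We first construct a rational homology cobordism $P$ between two lens spaces, whose fundamental group is the quaternion group $Q_8$.
Gluing its ends together gives $M$.
Since $Q_8$ is finite, topological surgery is available in $P$, and we use it to obtain $M^*$.

\subsection{An action of the quaternion group}

Regard $S^2$ as the unit sphere in $\C\times\R$, with poles $p_\pm=(0,\pm1)$.
Let
$$
r(z,t)=(iz,-t).
$$
This map has order $4$, reverses the orientation of $S^2$, and exchanges the poles.
Define orientation preserving diffeomorphisms of $S^2\times S^2$ by
$$
a(x,y)=(r^2y,x),\qquad b(x,y)=(ry,rx),\qquad c(x,y)=(rx,r^{-1}y).
$$
One checks that
$$
b=ac,\qquad a^2=c^2=(r^2,r^2),\qquad aca^{-1}=c^{-1}.
$$
So these maps generate a copy of $Q_8$.
For $g\in\{a,b,c\}$, let $\chi_g$ be the real character of $Q_8$ with kernel $\langle g\rangle$, and let $x_g\in H^1(Q_8;\Z/2)$ be the corresponding class.
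Recall that $x_c=x_a+x_b$ and $x_a^2+x_ax_b+x_b^2=0$.
The group $H^2(Q_8;\Z/2)\cong(\Z/2)^2$ has the three nonzero elements $x_a^2$, $x_b^2$, $x_c^2$.

Every nontrivial element of $Q_8$ has $(r^2,r^2)$ among its powers.
Hence the action is free away from the four points $(p_\pm,p_\pm)$.
These form two orbits,
$$
\{(p_+,p_+),(p_-,p_-)\}\quad\text{and}\quad\{(p_+,p_-),(p_-,p_+)\},
$$
with stabilizers $\langle a\rangle$ and $\langle b\rangle$, respectively.
Let $\tilde P$ be the complement of small invariant open balls about the four points, and put
$$
P=\tilde P/Q_8.
$$
Then $\pi_1(P)=Q_8$, and we use the same letters for classes of $Q_8$ and their pullbacks to $P$.
Let $l\to P$ be the $\Z$-bundle associated with $\chi_c$.

\begin{Lemma}\label{lem:P}
The compact oriented smooth manifold $P$ has the following properties.
\begin{enumerate}
\item Its boundary consists of two lens spaces $L_a$ and $L_b$, with fundamental groups $\langle a\rangle$ and $\langle b\rangle$. There is an orientation reversing diffeomorphism between them.
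\item $H_*(P;\Q)\cong H_*(S^3;\Q)$ and $H_*(P;l\otimes\Q)=0$.
\item $w_2(P)=x_c^2\ne0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Use the $\C$-coordinates $(z_1,z_2)$ of the two factors near each of the four points.
At $(p_+,p_+)$, the element $a$ acts by $(z_1,z_2)\mapsto(-z_2,z_1)$.
At $(p_+,p_-)$, the element $b$ acts by $(z_1,z_2)\mapsto(iz_2,iz_1)$.
These are elements of order $4$ in $\SU(2)$, and so they are conjugate in $\SU(2)$.
The coordinate $z$ induces opposite orientations of $S^2$ at $p_+$ and $p_-$.
This proves (1).

(2) The rational homology of $\tilde P$ lies in degrees $0$, $2$ and $3$.
In degree $0$, the representation of $Q_8$ is trivial.
In degree $2$, the element $c$ acts by $-1$, so neither the trivial character nor $\chi_c$ occurs.
In degree $3$, we have the permutation representation on the four boundary spheres modulo their sum, which is $1\oplus\chi_a\oplus\chi_b$.
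Taking the parts on which $Q_8$ acts trivially, and by $\chi_c$, we obtain (2).

(3) The action is the restriction of a linear action on $\C^2\oplus\R^2$.
On $\C^2$ it is given by a homomorphism to $\SU(2)$, so the associated bundle has $w_1=w_2=0$.
On $\R^2$, the element $a$ exchanges the two coordinates and $c$ acts by $-1$; this representation is $\chi_a\oplus\chi_b$.
The normal bundle of $S^2\times S^2$ is framed by the vector fields $(x,0)$ and $(0,y)$.
These are exchanged by $a$ and preserved by $c$, so the normal bundle is associated with $1\oplus\chi_c$.
Thus, in degrees at most $2$,
$$
(1+w_2(P))(1+x_c)=(1+x_a)(1+x_b).
$$
It follows that $w_2(P)=x_ax_b=x_a^2+x_b^2=x_c^2$.
This is nonzero, because $H^2(\pi_1(P);\Z/2)\to H^2(P;\Z/2)$ is injective.
\end{proof}

\subsection{The smooth manifold $M$}

Glue $L_a$ to $L_b$ by an orientation reversing diffeomorphism.
Let $M$ be the resulting closed oriented smooth manifold, and let $L\subset M$ be the image of $\partial P$.
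The restrictions of $l$ to $L_a$ and $L_b$ are both nontrivial, and $H^1(L;\Z/2)=\Z/2$.
So $l$ extends to a $\Z$-bundle on $M$, which we denote by the same letter.

The lens space $L$ is a rational homology sphere, and $H_*(L;l\otimes\Q)=0$.
By \lemref{lem:P}(2) and the Mayer-Vietoris sequence, $M$ has the rational homology of $S^1\times S^3$, and $b_q(M;l)=0$ for all $q$.

With $\Z/2$ coefficients, we have the exact sequence
$$
H^1(P)\to H^1(L)\to H^2(M)\to H^2(P),
$$
in which the first map is the difference of the restrictions to $L_a$ and $L_b$.
The class $x_a$ vanishes on $L_a$ but not on $L_b$.
So the first map is onto, and the last map is injective.
By \lemref{lem:P}(3), we conclude that $w_2(M)=w_1(\lambda)^2$.
This proves (1) and (2) of \thmref{thm:star}.

\subsection{The topological manifold $M^*$}

Let $V$ be a compact connected oriented $4$-manifold with fundamental group $\pi$, and let $u\colon V\to B\pi$ be the classifying map.
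The surgery obstruction of the normal map corresponding to $(k,0)$ under \eqref{eq:normal} is
\begin{equation}\label{eq:kappa}
\kappa_2\bigl(u_*(k\cap[V])\bigr)\in L_4^h(\Z[\pi]),
\end{equation}
where $\kappa_2\colon H_2(\pi;\Z/2)\to L_4^h(\Z[\pi])$ is a homomorphism which is natural in $\pi$ \cite{TW,Davis}.
The following fact is known to experts; we derive it from the computation of projective $L$-groups.

\begin{Lemma}\label{lem:kappa}
For $\pi=Q_8$, the homomorphism $\kappa_2$ is zero.
\end{Lemma}

\begin{proof}
The group $L_4^p(\Z[\pi])$ is torsion free for every finite $2$-group $\pi$ \cite{HM}, and $\tilde K_0(\Z[Q_8])=\Z/2$ \cite{Swan}.
By the Rothenberg sequence
$$
\hat H^1(\Z/2;\tilde K_0(\Z[Q_8]))\to L_4^h(\Z[Q_8])\to L_4^p(\Z[Q_8]),
$$
the torsion subgroup of $L_4^h(\Z[Q_8])$ has order at most $2$.
Every automorphism of $Q_8$ therefore acts trivially on this subgroup, which contains the image of $\kappa_2$.

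An automorphism of order $3$ permutes $x_a^2$, $x_b^2$, $x_c^2$ cyclically.
Dually, it permutes the three nonzero elements of $H_2(Q_8;\Z/2)$ cyclically.
By naturality, $\kappa_2$ takes the same value on all three.
Their sum is zero, so this value is annihilated by $3$ as well as by $2$.
\end{proof}

\begin{proof}[Proof of \thmref{thm:star}]
Only (3) remains.
Since $w_2(P)\ne0$, Poincar\'e duality and Wu's formula give a class $k\in H^2(P,\partial P;\Z/2)$ with
$$
\langle k^2,[P]\rangle=\langle w_2(P)\cup k,[P]\rangle=1.
$$
Consider the topological normal map to $P$ which corresponds to $(k,0)$ under \eqref{eq:normal}.
Its surgery obstruction vanishes by \eqref{eq:kappa} and \lemref{lem:kappa}.

For a finite fundamental group, a $4$-dimensional topological normal map which is a homeomorphism on the boundary and has trivial surgery obstruction is normally bordant, relative to the boundary, to a homotopy equivalence \cite[Theorem 11.3A]{FQ}.
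Thus we obtain a homotopy equivalence $P^*\to P$ which is a homeomorphism on the boundary and has Kervaire class $k$.
By \eqref{eq:ks}, $\ks(P^*)=1$.

Identify $\partial P^*$ with $\partial P$, and glue its two components by the diffeomorphism used for $M$.
The result is a closed topological manifold $M^*$ with a homotopy equivalence $M^*\to M$.
The gluing takes place in a smooth collar, so $\ks(M^*)=\ks(P^*)=1$.
\end{proof}

\end{document}
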